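\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,graphicx}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\mathit{dist}}
\newcommand{\ind}{\mathit{ind}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1~}}

\title{Sparse and Light Spanners for General Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every weighted graph with $n$ vertices and $m$ edges has a $((2k-1)(1+\eps))$-spanner with $O(n^{1+1/k})$ edges and weight $O(n^{1/k}/\eps)\cdot\omega(MST)$. The greedy algorithm finds one, but slowly. The fast construction of Elkin and Solomon loses a factor of $k$ in size, weight and time. The best subsequent one, by Le and Solomon, loses a factor of $\mathrm{poly}(1/\eps)$ in all three.

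We attain the bounds known for the greedy spanner by a Las Vegas algorithm with expected running time $O(m)$ on a word RAM. No hidden constant depends on $k$ or $\eps$. We can also take $\eps=0$: in the same time we build a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges and weight $O(k\cdot n^{1/k+1/k^2})\cdot\omega(MST)$. Even with no weight guarantee, the best time known for this stretch and size, for general $k$, was $O(k\cdot n^{2+1/k})$.

For $k=2$ our weight bounds are optimal. We show that the worst-case lightness at stretch $3(1+\eps)$ is $\Theta(\min\{\sqrt n/\eps,\;n^{3/4}\})$ for all $0\le\eps\le1/2$.
\end{abstract}

\section{Introduction}

\noindent{\bf 1.1~ Centralized Algorithms.~}
Let $G=(V,E)$ be a connected undirected graph with $n$ vertices, $m$ edges and positive weights $\omega$. A subgraph $H$ is a \emph{$t$-spanner} if $\dist_H(u,v)\le t\cdot\dist_G(u,v)$ for all $u,v\in V$. Its \emph{lightness} is $\omega(H)/\omega(MST(G))$. Spanners go back to Peleg and Sch\"affer \cite{PS89}. Alth\"ofer et al.\ \cite{ADDJS93} proved that the greedy $(2k-1)$-spanner has $O(n^{1+1/k})$ edges, which is optimal under the girth conjecture of Erd\H{o}s. A long sequence of papers \cite{CDNS92,ENS15,CW18,FS20,LS23,Bod23} established that at stretch $(2k-1)(1+\eps)$ the greedy spanner has lightness $O(n^{1/k}/\eps)$. Computing it takes $O(m(n^{1+1/k}+n\log n))$ time.

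Elkin and Solomon \cite{ES} gave a fast alternative. For constant $\eps$ it produces $O(k n^{1+1/k})$ edges and lightness $O(k n^{1/k})$ in time $O(km+\min\{n\log n,m\alpha(n)\})$. After improvements in \cite{EN19,ADFSW19}, Le and Solomon \cite{LS22} removed the factors of $k$. Their algorithm runs in time $O(m\alpha(m,n))$ for constant $\eps$, but its size, lightness and time all grow polynomially in $1/\eps$. The construction with lightness $O(n^{1/k}/\eps)$ in \cite{LS23} is not fast, and combining the two properties is left open there.

For stretch exactly $2k-1$ there is a gap even if weight is ignored. The algorithm of Baswana and Sen \cite{BS07}, derandomized in \cite{RTZ05}, gives $O(kn^{1+1/k})$ edges in $O(km)$ time. That of Roditty and Zwick \cite{RZ04} gives $O(n^{1+1/k})$ edges in $O(kn^{2+1/k})$ time. As far as we know, size $O(n^{1+1/k})$ in linear time was available only for $k=O(1)$, by \cite{BS07}, and for $k=\Omega(\log n)$, by \cite{LS22}.

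We close both gaps. In expected time $O(m)$ we construct either of the following.
\begin{itemize}
\item A $((2k-1)(1+\eps))$-spanner with $O(n^{1+1/k})$ edges and lightness $O(n^{1/k}/\eps)$, for any $0<\eps\le1$ (Theorem \ref{th:main}).
\item A $(2k-1)$-spanner with $O(n^{1+1/k})$ edges and lightness $O(K n^{1/k+1/k^2})$, where $k\ge2$ and $K=\min\{k,\lceil(\log n)/k\rceil\}$ (Theorem \ref{th:exact}).
\end{itemize}
The stretch, size and lightness bounds hold for every outcome of the random choices. The hidden constants are absolute, though large. For constant $\eps$ we also give a deterministic $O(m)$-time version (Theorem \ref{th:det}). We do not know how to derandomize the two results above in general. Table \ref{tab} lists the bounds side by side.

\begin{table}[ht]
\centering
\resizebox{\textwidth}{!}{
\begin{tabular}{|c||c|c|c|c|}
\hline
construction & stretch & edges & lightness & time\\
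\hline\hline
Greedy \cite{ADDJS93,LS23,Bod23} & $(2k-1)(1+\eps)$ & $n^{1+1/k}$ & $n^{1/k}/\eps$ & $m(n^{1+1/k}+n\log n)$\\
\cite{ES}, constant $\eps$ & $(2k-1)(1+\eps)$ & $kn^{1+1/k}$ & $kn^{1/k}$ & $km+\min\{n\log n,m\alpha(n)\}$\\
\cite{LS22} & $(2k-1)(1+\eps)$ & $n^{1+1/k}\,\mathrm{poly}(1/\eps)$ & $n^{1/k}\,\mathrm{poly}(1/\eps)$ & $m\alpha(m,n)\,\mathrm{poly}(1/\eps)$\\
{\bf Theorem \ref{th:main}} & $(2k-1)(1+\eps)$ & $n^{1+1/k}$ & $n^{1/k}/\eps$ & $m$ (expected)\\
\hline
\cite{BS07,RTZ05} & $2k-1$ & $kn^{1+1/k}$ & -- & $km$\\
\cite{RZ04} & $2k-1$ & $n^{1+1/k}$ & -- & $kn^{2+1/k}$\\
{\bf Theorem \ref{th:exact}} & $2k-1$ & $n^{1+1/k}$ & $Kn^{1/k+1/k^2}$ & $m$ (expected)\\
\hline
\end{tabular}}
\caption{\label{tab}Earlier and new bounds, up to constant factors.}
\end{table}

\head{1.2~ Lower Bounds.}
Bodwin and Flics \cite{BF24} showed that lightness must depend on $\eps$. For constant $k$ and $\eps=\Theta(n^{-1/(2k-1)})$ they proved a bound of $\Omega((n/\eps)^{1/k})$, assuming the girth conjecture for $k-1$. They left open whether the factor $1/\eps$ is needed. For $3$-spanners the known lightness bounds were their $\Omega(n^{2/3})$ and the $O(n)$ of \cite{ADDJS93}. (For larger $k$, applying \cite{LS23} with $k-1$ gives stretch $2k-1$ and lightness $O(kn^{1/(k-1)})$.) We settle the case $k=2$: the answer at stretch $3(1+\eps)$ is $\Theta(\min\{\sqrt n/\eps,n^{3/4}\})$, by Theorems \ref{th:main}, \ref{th:exact} and \ref{th:lower}. Tightness for $k\ge3$ remains open.

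\head{1.3~ Our Techniques.}
Earlier fast algorithms cut the weights into narrow classes and pay about $d=n^{1/k}$ edges per vertex in each class. We show that a vertex need pay this price in only $O(1)$ classes. Let $D(v)$ be the distance from $v$ to a random set of about $\sqrt n$ vertices. The critical weight for $v$ is $2D(v)/k$. Lighter edges see only small balls, and a single clustering handles all of them. For heavier edges, $v$ reaches the sample in less than half of the permitted radius. The spare radius lets us grow clusters at a slower rate, and $j$ classes above the critical weight the price falls to $d\cdot2^{-\Omega(j)}$. This yields exact stretch and size $O(n^{1+1/k})$.

Inserting this algorithm into the transformation of \cite{CDNS92,ES} gives lightness $O(kn^{1/k}/\eps)$. To remove the factor $k$ we use a hierarchy of clusters with a potential, an approach due to \cite{CW18,BLW17,LS23}. Our hierarchy gains potential from a single rule, which merges a cluster that has at least three neighbors with those neighbors. A direct analysis would charge each unit of potential $\log(1/\eps)$ times. We avoid this by first grouping the dense parts of each level into a small number of \emph{hubs}. Over the next $\log(1/\eps)$ levels, apart from the first few, edges that touch a hub can be routed through the hubs at little cost.

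\head{1.4~ Related Work.}
Several of our tools are borrowed. Ball growing is from \cite{Awe85,PS89,HZ96}. Truncated geometric radii are from \cite{LinS93,Bar96}, and the related exponential shifts were applied to spanners in \cite{MPVX15,EN19}. Bounding a ball by the distance to a sample is from \cite{TZ05}, and joining each vertex to each of a few clusters is from \cite{BS07}. Our lower bound adapts a partition of the affine plane that Axenovich and Martin \cite{AM20} used for a problem in extremal graph theory.

\head{1.5~ Organization.}
Section \ref{sec:sparse} builds sparse spanners with exact stretch. Section \ref{sec:light} uses them to build light spanners. Section \ref{sec:var} gives the exact-stretch and deterministic variants, and Section \ref{sec:lower} proves the lower bound.

\head{1.6~ Preliminaries.}
We work on a word RAM with the usual arithmetic, including multiplication, and weights are integers that fit in a word. (The word RAM of \cite{LS22} does without multiplication.) In this model minimum spanning trees \cite{FW94} and undirected shortest-path forests \cite{Tho99} can be found deterministically in linear time. Logarithms are binary by default.

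We say that $H$ \emph{$t$-spans} an edge $e=(u,v)$ if $\dist_H(u,v)\le t\cdot\omega(e)$. A subgraph that $t$-spans every edge is a $t$-spanner. Our auxiliary graphs have edges that stand for edges of $G$. In such a graph we discard loops and keep the lightest of any parallel edges, which takes linear time. Adding an auxiliary edge to $H$ means adding the edge of $G$ that it stands for. We rely on three known algorithms, none of which needs a connected input.

\begin{theorem}[\cite{HZ96}]\label{th:HZ}
An unweighted graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges, computable deterministically in $O(m+n)$ time.
\end{theorem}

\begin{theorem}[\cite{BS07}]\label{th:BS}
The Baswana--Sen algorithm finds a $(2k-1)$-spanner of a weighted graph, of expected size $O(kn^{1+1/k})$, in expected time $O(k(m+n))$. Its first $i<k$ clustering rounds take expected time $O(i(m+n))$. They produce a subgraph $H$ of expected size $O(i\,n^{1+1/k})$, a set $S$ of centers with $\Ex|S|=n^{1-i/k}$, and a set $E'$ of unprocessed edges. The subgraph $H$ $2i$-spans every edge outside $E'$, and $\dist_H(v,S)\le i\cdot\omega(e)$ for each $e\in E'$ and each endpoint $v$ of $e$.
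\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{LS22}}]\label{th:LS}
For every constant $0<\eps<1$, a weighted graph has a $((2k-1)(1+\eps))$-spanner with $O(n^{1+1/k})$ edges, computable deterministically in $O(m+n)$ time.
\end{theorem}

\section{The Sparse Construction}\label{sec:sparse}

Fix $n,k\ge2$ and put
\[
\lambda=\lceil(\log n)/k\rceil,\qquad d=2^\lambda,\qquad K=\min\{k,\lambda\}.
\]
Thus $n\le d^k$ and $d\le2n^{1/k}$. The lemmas of this section concern graphs with $N\le d^k$ vertices and $M$ edges, and \emph{linear time} means expected time $O(N+M)$.

\subsection{The Carving Procedure}

Procedure $Carve$ ignores weights. It receives a graph $F$, an integer $r\ge1$, a probability $p$, and disjoint nonempty vertex sets $Q_1,Q_2,\ldots$ that cover $V(F)$, called \emph{seeds}. Let $F_i$ be what is left of $F$ before step $i$. Step $i$ is as follows.
\begin{enumerate}
\item Draw $R\in\{0,\ldots,r-1\}$ with $\Pr[R\ge t]=p^t$ for $0\le t\le r-1$.
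\item Run a BFS in $F_i$ from $Q_i\cap V(F_i)$ to depth $R+1$, and output the BFS forest.
\item Delete the vertices of depth at most $R$, together with their edges.
\end{enumerate}

\begin{lemma}\label{lm:carve}
Procedure $Carve$ takes linear time. For each edge of $F$, the output connects its two endpoints to vertices of one seed, by paths with at most $2r-1$ edges in total. Suppose that for every outcome at most $b_i$ vertices of $F_i$ are at exactly $r$ hops from $Q_i\cap V(F_i)$. Then the expected output size is at most $|V(F)|/p+p^{r-1}\sum_ib_i$.
\end{lemma}
\begin{proof}
We draw $R$ by tossing one coin per nonempty BFS layer, and we scan the adjacency lists only of vertices that get deleted. This takes linear time. Every vertex, and hence every edge, is eventually deleted. When an edge is deleted, its endpoints have depths at most $r-1$ and at most $r$.

Condition on the steps before $i$, and consider a vertex at $t$ hops from the seed, where $1\le t\le r$. It receives a parent edge with probability $p^{t-1}$. If $t<r$, it is deleted with probability $p^t$. So the expected output of step $i$ is at most $1/p$ times the expected number of deleted vertices, plus $p^{r-1}b_i$. Each vertex is deleted once.
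\end{proof}

An \emph{$h$-sample} of a weighted graph is a set $S$ that contains each vertex independently with probability $d^{-h}$. Given $S$, let $D(v)=\dist(v,S)$, which may be infinite. If it is finite, let $c(v)\in S$ be the root of $v$ in a shortest-path forest grown from $S$.

\begin{lemma}\label{lm:early}
Let $S$ be an $h$-sample, $h\ge1$. Let $D'(v)\le D(v)$ be numbers determined by $S$, and suppose that the vertices are given sorted by $D'$. Call $e=(u,v)$ \emph{early} if $h\cdot\omega(e)<\max\{D'(u),D'(v)\}$. In linear time one can select at most $2dN$ edges in expectation, so that the endpoints of every early edge are connected by at most $2h-1$ selected edges.
\end{lemma}
\begin{proof}
Run $Carve$ on the early edges with $r=h$ and $p=1/d$. The seeds are the single vertices, in non-increasing order of $D'$. At the step of $v$ all preceding vertices are gone, so every remaining edge is lighter than $D'(v)/h$. Hence every vertex at $h$ hops from $v$ lies in $B(v)=\{x:\dist(v,x)<D(v)\}$.

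List the vertices by distance from $v$. All of $B(v)$ precedes the first sampled vertex, so $\Ex|B(v)|\le d^h$. Apply Lemma \ref{lm:carve} for fixed $S$, and then average over $S$. The expected size is at most $dN+d^{1-h}\cdot Nd^h=2dN$.
\end{proof}

\subsection{Nearly Equal Weights}

When $\lambda<k$, the integer $k^-=\lfloor k\lambda/(\lambda+1)\rfloor\ge\lambda$ satisfies
\begin{equation}\label{eq:kminus}
(2k^--1)(1+1/\lambda)\le2k-1\qquad\mbox{and}\qquad d^{\,k/k^-}\le8d.
\end{equation}
The second inequality holds since $\lambda k/k^-<(\lambda+1)(1+1/k^-)\le\lambda+3$.

\begin{lemma}\label{lm:narrow}
If all weights are within a factor $1+1/K$ of each other, a $(2k-1)$-spanner of expected size $O(dN)$ can be built in linear time.
\end{lemma}
\begin{proof}
If $\lambda<k$, ignore the weights and apply Theorem \ref{th:HZ} with $k^-$. The claim follows from (\ref{eq:kminus}).

Now let $k\le\lambda$, so that $K=k$. We may assume $M>dN$, as otherwise we output the whole graph. Take a $(k-1)$-sample $S$, so $\Ex|S|\le d$, and add its shortest-path forest to the spanner. Sort the vertices by $D$, in time $O(N\log N)=O(N\lambda^2)=O(M)$. Apply Lemma \ref{lm:early} with $D'=D$. The early edges get stretch at most $(2k-3)(1+1/k)<2k-1$.

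For each vertex $u$ and each $s\in S$, add the lightest non-early edge $(u,v)$ with $c(v)=s$, if there is one. This takes linear time and adds at most $N|S|$ edges. Let $e=(u,v)$ be non-early, and let $e'=(u,v')$ be the edge added for $u$ and $c(v)$. The spanner has a $u$--$v$ walk of length
\[
\omega(e')+D(v')+D(v)\le k\cdot\omega(e')+(k-1)\cdot\omega(e)\le(2k-1)\cdot\omega(e).\qedhere
\]
\end{proof}

\subsection{Weights Within a Factor of Two}

The next lemma is the heart of the construction.

\begin{lemma}\label{lm:two}
If all weights lie in $[1,2)$, up to a common scaling, then a $(2k-1)$-spanner of expected size $O(dN)$ can be built in linear time.
\end{lemma}
\begin{proof}
Again assume $M>dN$. Let $h=\lfloor k/2\rfloor\ge k/3$. Take an $h$-sample $S$, so $\Ex|S|\le d^{k-h}$, and add its shortest-path forest to the spanner. Put $\tau_i=1+i/K$ for $0\le i\le K$. For an edge $e$, let $\ind(e)$ be the index $i$ with $\tau_i\le\omega(e)<\tau_{i+1}$. For a vertex $v$, let $\ind(v)$ be the largest $i\in\{1,\ldots,K\}$ with $h\tau_i\le D(v)$, or $0$ if there is none.

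Apply Lemma \ref{lm:early} with $D'(v)=h\tau_{\ind(v)}$ if $\ind(v)\ge1$, and $D'(v)=0$ otherwise. An edge $e=(u,v)$ is early exactly when $\ind(e)<\max\{\ind(u),\ind(v)\}$. These edges get stretch at most $2(2h-1)<2k-1$.

The \emph{age} of any other edge is $\ind(e)-\min\{\ind(u),\ind(v)\}$, an integer in $[0,K)$. Let $G_{i,j}$ consist of the non-early edges of index $i$ and age $j$, and of their endpoints. Let $N_{i,j}$ be its number of vertices. Every vertex $v$ of $G_{i,j}$ has $i-j\le\ind(v)\le i$. Hence, for every $S$ and every $j$,
\begin{equation}\label{eq:load}
\sum_iN_{i,j}\le(j+1)N.
\end{equation}
For $j<60$ we apply Lemma \ref{lm:narrow} to each $G_{i,j}$. By (\ref{eq:load}) this adds $O(dN)$ edges in expectation.

For $j\ge60$ put
\[
y=jk/K,\qquad z=\lceil y/8\rceil,\qquad r=k-h+z,\qquad p=2^{\lfloor j/8\rfloor}/d.
\]
Since $60\le j<K$, we have $j\le y<k$, $r\le k$ and $p<1$. Run $Carve$ on each $G_{i,j}$ with these $r$ and $p$. Two vertices $u,v$ are in the same seed if $c(u)=c(v)$.

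\smallskip\noindent\emph{Stretch.}
Each edge of $G_{i,j}$ has an endpoint of index $i-j$, and the distance from this endpoint to $S$ is below $h\tau_{i-j+1}=h\tau_{i+1}-hj/K$. So all vertices $v$ of $G_{i,j}$ have $D(v)<(h+1)\tau_{i+1}-hj/K$. Two vertices of one seed are connected through their common root. By Lemma \ref{lm:carve}, the spanner distance between the endpoints of an edge of $G_{i,j}$ is at most
\begin{align*}
(2r-1)\tau_{i+1}+2(h+1)\tau_{i+1}-\frac{2hj}{K}
&=(2k+2z+1)\tau_{i+1}-\frac{2hj}{K}\\
&\le(2k-1)\tau_i+\frac{2k}{K}+4(z+1)-\frac{2y}{3}\\
&\le(2k-1)\tau_i+y\Big(\frac{10}{j}+\frac12-\frac23\Big)\;\le\;(2k-1)\tau_i .
\end{align*}
Here we used $\tau_{i+1}\le2$, $k/K=y/j$, and $4(z+1)\le y/2+8\le y/2+8y/j$.

\smallskip\noindent\emph{Size.}
Since $K\le\lambda$, we have $\lambda z\ge jk/8\ge\lfloor j/8\rfloor r$. Therefore
\[
p^r\cdot\Ex|S|\le p^rd^{k-h}=2^{\lfloor j/8\rfloor r-\lambda z}\le1 .
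\]
Fix $S$. The graph $G_{i,j}$ has at most $|S|$ seeds, and in Lemma \ref{lm:carve} we may use the bound $N_{i,j}$ for each of them. The parameters $r$ and $p$ do not depend on $i$. By (\ref{eq:load}), the graphs of age $j$ together contribute at most $(j+1)Np^{-1}(1+p^r|S|)$ edges in expectation. Averaging over $S$ and summing over $j$ gives at most
\[
\sum_{j\ge60}2(j+1)\,2^{-\lfloor j/8\rfloor}\cdot dN=O(dN).
\]

\noindent\emph{Time.}
As $K\le d\le M$, bucket sorting orders the vertices by index and forms the graphs $G_{i,j}$ in linear time. Each edge then takes part in one call to a linear-time procedure.
\end{proof}

\subsection{Arbitrary Weights}

\begin{theorem}\label{th:sparse}
For any weighted graph and any integer $k\ge1$, a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges can be built in expected time $O(m+n)$.
\end{theorem}
\begin{proof}
It suffices to achieve the size bound in expectation, since we can repeat until the size is at most twice that bound. For $k\le16$ use Theorem \ref{th:BS}. Otherwise run its first $16$ rounds, obtaining $H$, $S$ and $E'$. Edges outside $E'$ have stretch at most $32<2k-1$. Compute $\rho(v)=\dist_H(v,S)$ and a nearest center for every $v$. We split $E'$ in two.

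First consider the edges $e=(u,v)\in E'$ with $\omega(e)<\min\{\rho(u),\rho(v)\}$. Group them by $\lfloor\log\omega(e)\rfloor$, and apply Lemma \ref{lm:two} to each group with its endpoints. Such an edge at $v$ has weight in $[\rho(v)/16,\rho(v))$, so $v$ occurs in at most five groups. The expected total size is $O(dn)$ and the time is linear.

Let $E''$ be the rest of $E'$. Every vertex $v$ incident on $E''$ adds to $H$ its lightest edge $e_v\in E''$. One endpoint of $e_v$ is within $\omega(e_v)$ of a center, which we call $\pi(v)$. Thus $\dist_H(v,\pi(v))\le2\omega(e)$ for every $e\in E''$ at $v$. Form a graph on $S$ with an edge $(\pi(u),\pi(v))$ of weight $\omega(e)$ for each $e=(u,v)\in E''$. Apply Theorem \ref{th:LS} to it with $\eps=1/2$ and parameter $\lfloor k/8\rfloor\ge k/16$, and add the result to $H$. This adds $O(|S|\cdot n^{16/k})$ edges, which is $O(n)$ in expectation.

The auxiliary spanner has stretch $t\le3k/8-3/2$. Each of its edges, of weight $w$, yields a walk of length at most $5w$ in $H$ between the two centers. So the edges of $E''$ have stretch at most $4+5t<2k-1$.
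\end{proof}

\section{The Light Construction}\label{sec:light}

\subsection{The Algorithm}

Algorithm $HeavySp$ receives $G$, an integer $k\ge1$, a number $0<\eps\le1$ and an integer $1\le N\le n$. It spans all edges above a certain weight; the lighter ones will be left to Theorem \ref{th:sparse}. Compute an MST $T$, start with $H=T$, and put
\[
L=2\omega(T),\quad w_j=32^jL/N,\quad J=\lceil\log_{32}N\rceil,\quad \ell=5+\lceil\log_{32}(1/\eps)\rceil,\quad\Delta=\lceil N^{1/k}\rceil .
\]
Note that $32^\ell=O(1/\eps)$. We also use two constants, $a=2^{16}$ and $k_0=2^{29}$.

For $\ell\le j\le J$, let $E_j$ be the set of edges with weight in $(w_j/64,\,w_j/2]$. For $j<\ell$, let $E_j=\emptyset$. Edges heavier than $w_J/2\ge\omega(T)$ are $1$-spanned by $T$.

\head{Cells and anchors.}
Regard the edges of $T$ as line segments, so that $\dist_H$ is defined for all points of $T$. Cut an Euler tour of $T$, parametrized by $[0,L]$, into $N$ closed \emph{cells} of length $w_0$. The position of a vertex is the time of its first visit.

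For an endpoint $v$ of an edge $e\in E_j$, round the position of $v$ down to a multiple of $w_{j-\ell}$. The resulting point of the tour is an \emph{anchor} of $e$. It is the first point of a cell, and we assign it to that cell only. An anchor is within distance $w_{j-\ell}$ of its endpoint. Hence adding $e$ to $H$ connects its two anchors by a path of length at most
\begin{equation}\label{eq:anchor}
\omega(e)+2w_{j-\ell}\le w_j .
\end{equation}

\head{Clusters.}
At level $j$ we keep a partition $\cP_j$ of the cells into \emph{clusters}, and a tree $T_j$ on $\cP_j$ in which adjacent clusters share a point of $T$. An edge of $G$ is said to join the clusters that hold its anchors. Every cell has a \emph{mass}, initially $w_0$, and the mass of a set of cells is the sum. To reset the mass of a cluster, we multiply the masses of its cells by a common factor. The algorithm stores only the masses of clusters. We write $\mu_j$ for the masses at the moment $\cP_j$ is formed.

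Procedure $Regroup(R)$ acts on a rooted tree of clusters, from the leaves upward. Each cluster forms a group with the unfinished groups of its children. A group is \emph{finished} if its mass is at least $R$. If the group of the root is unfinished, it is merged into an adjacent finished group, provided there is one. The groups become the new clusters, and any mass above $4R$ is reset to $4R$. Contracting the groups gives the new tree. We obtain $\cP_0$ and $T_0$ by applying $Regroup(24w_0)$ to the path of cells.

An edge of $E_j$ is \emph{local} if it joins equal or $T_j$-adjacent clusters of $\cP_j$, and \emph{remote} otherwise. Let $\cA_j\subseteq\cP_j$ be the set of clusters that hold an anchor of a remote edge of $E_j$.

\head{The main loop.}
For $j=0,1,\ldots,J$ we perform four steps; for $j<\ell$ only the last is needed. If $k<k_0$, we skip Steps 1 and 2 and declare all edges of $E_j$ \emph{new}.
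\begin{enumerate}
\item \emph{Hubs.} Consider the unweighted graph of remote edges on $\cA_j$. While it has a node, pick one, and let $X_t$ be its ball of $t$ hops in the remaining graph.
\begin{itemize}
\item If $|X_{t+1}|\le\Delta|X_t|$ for some $t<a$, take the first such $t$. Add a BFS tree of $X_{t+1}$ to $H$ and delete $X_t$. The edges deleted with it, including parallel copies, are \emph{settled}.
\item Otherwise $|X_a|>\Delta^a$. Add a BFS tree of $X_a$ to $H$, delete $X_a$, and call it a \emph{$j$-level hub}.
\end{itemize}
Each unsettled remote edge has an anchor in a hub. If a cluster outside the hubs holds an anchor of such an edge, add one such edge to $H$ and attach the cluster to the hub at its other end. Now both anchors of every unsettled remote edge lie in $j$-level hubs. There are at most $|\cA_j|/\Delta^a$ of these hubs.

\item \emph{Old edges.} An unsettled remote edge of $E_j$ is \emph{old} if one of its anchors lies in an $i$-level hub with $j-\ell\le i\le j-5$. Otherwise it is \emph{new}. For each $A\in\cA_j$ that holds an anchor of an old edge, add one such edge to $H$. Let $\pi(A)$ be a hub, of level in $[j-\ell,j-5]$, that holds an anchor of the chosen edge. Form an unweighted graph on the hubs $\pi(A)$, with an edge $(\pi(A),\pi(A'))$ for each old edge joining $A$ and $A'$. Apply Theorem \ref{th:HZ} to it with parameter $k'=\lceil k/a\rceil$, and add the result to $H$.

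\item \emph{New edges.} Let $\cU_j$ be the set of clusters of $\cP_{j-\ell}$ that hold an anchor of a new edge of $E_j$. The new edges, with their weights, form a graph on $\cU_j$. Apply Theorem \ref{th:sparse} to it with parameter $k$, and add the result to $H$.

\item \emph{The next level.} Let $\Gamma$ be the simple graph on $\cP_j$ formed by $T_j$ and all remote edges of $E_j$. Let $Z$ be its set of nodes of degree at least $3$, and let $Y_j$ consist of $Z$ and its neighbors. Choose a maximal $Z'\subseteq Z$ whose nodes have pairwise disjoint closed neighborhoods. A BFS from $Z'$ in $\Gamma[Y_j]$ partitions $Y_j$ into trees. Add the remote edges of these trees to $H$. Merge each tree into one cluster, and reset its mass to $6w_j$ plus the largest mass of a path in the tree. Contract these clusters in $T_j$ and take a spanning tree of the result. Apply $Regroup(24w_{j+1})$ to obtain $\cP_{j+1}$ and $T_{j+1}$.
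\end{enumerate}

\subsection{The Analysis}

All diameters below are measured by $\dist_H$.

\head{3.2.1~ The Clusters.}
By construction $\cP_j$ refines $\cP_{j+1}$. The next lemma collects the other properties of the hierarchy.

\begin{lemma}\label{lm:clusters}
\begin{enumerate}
\item[(i)] Each $A\in\cP_j$ has diameter at most $\mu_j(A)\le96w_j$. If $|\cP_j|>1$, then $\mu_j(A)\ge24w_j$.
\item[(ii)] The mass of a cell never increases.
\item[(iii)] $\sum_jw_j|Y_j|\le L$ and $\sum_jw_j|\cA_j|=O(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that each cluster given to $Regroup(R)$ has mass at most $R$ and diameter at most its mass. This is true of the cells. Adjacent clusters share a point, so each group has diameter at most its mass. A finished group consists of one cluster and of adjacent groups of mass below $R$, so its diameter is at most $3R$. It is at most $4R$ after absorbing the group of the root. This gives (i) for the output, with $R=24w_j$, and no mass increases.

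Now assume (i) at level $j$ and consider Step 4. By maximality, every node of $Z$ is within two hops of $Z'$ in $\Gamma[Y_j]$. So the BFS trees cover $Y_j$ and have depth at most $3$. A path in such a tree has at most $7$ nodes and $6$ edges. By (\ref{eq:anchor}), the new mass of the merged cluster bounds its diameter. This mass is at most $(7\cdot96+6)w_j\le24w_{j+1}$, as $Regroup$ requires.

The closed neighborhoods of the roots are disjoint, so each root has at least three children. A tree therefore has $q\ge4$ nodes, and every path in it misses at least $\max\{1,q-7\}\ge q/8$ of them. Merging the tree lowers its mass by at least $24w_j\cdot q/8-6w_j\ge qw_j$. This completes (i) and (ii). The initial total mass is $L$, so $\sum_jw_j|Y_j|\le L$.

A cluster in $\cA_j\setminus Z$ has degree at most $2$ in $\Gamma$ and has an edge outside $T_j$. Hence it is a leaf of $T_j$. The number of leaves is at most $2+\sum_{A\in Z}\deg_{T_j}(A)$. This is at most $2+2|Y_j|$, because the edges of $T_j$ at $Z$ form a forest on $Y_j$. Thus $|\cA_j|\le3|Y_j|+2$. Since $\sum_{j\le J}w_j=O(L)$, (iii) follows.
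\end{proof}

By (i) and (ii), and since $32^J\le32N$,
\begin{equation}\label{eq:count}
|\cP_j|=O(N/32^j)\qquad\mbox{for }0\le j\le J.
\end{equation}

\head{3.2.2~ Stretch.}
The slack $\eps$ is used only for new edges.

\begin{lemma}\label{lm:stretch}
The graph $H$ $((2k-1)(1+\eps))$-spans every edge $e\in E_j$.
\end{lemma}
\begin{proof}
Recall that $w_j<64\,\omega(e)$. Passing from the anchors of $e$ to its endpoints costs at most $2w_{j-\ell}\le w_j$.

\emph{New edges.} The spanner of Step 3 connects the clusters of the two anchors by a path $e_1,\ldots,e_q$ of weight at most $(2k-1)\omega(e)$. The path meets $q+1$ clusters, each of diameter at most $96w_{j-\ell}$. By (\ref{eq:anchor}), the endpoints of $e$ are at distance at most $\sum_i\omega(e_i)+98(q+1)w_{j-\ell}$. The choice of $\ell$ gives $196w_{j-\ell}\le\eps w_j/64$, and every edge of $E_j$ is heavier than $w_j/64$. So the distance is at most $\omega(e)$ if $q=0$, and at most $(1+\eps)\sum_i\omega(e_i)$ otherwise.

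In the remaining cases $k\ge k_0$.

\emph{Local and settled edges.} The anchors are connected through at most $2a$ clusters of $\cP_j$ and at most $2a-1$ added edges of $E_j$. The endpoints are at distance at most $194a\,w_j<12416a\cdot\omega(e)<(2k_0-1)\omega(e)$.

\emph{Old edges.} An $i$-level hub is a tree of clusters of depth at most $a+1$, so its diameter is at most $97(2a+3)w_i\le w_{i+5}$. Thus the hubs used in Step 2 have diameter at most $w_j$. Fix a point in each of them. All points of a cluster $A$ are within $(96+1+1)w_j$ of the point of $\pi(A)$. So each edge of the auxiliary spanner yields a path of length at most $197w_j$ between the points of its two hubs. As $k'\le2k/a$, the endpoints of $e$ are at distance at most
\[
(2k'-1)\cdot197w_j+197w_j=394k'w_j<(50432/a)\cdot k\cdot\omega(e)<k\cdot\omega(e).\qedhere
\]
\end{proof}

\head{3.2.3~ Number of Edges.}
The graph of Step 2 has at most $\Delta^{-a}\sum_{i=j-\ell}^{j-5}|\cA_i|$ nodes, and also at most $N$ nodes. Its spanner has $O(N^{1/k'})=O(\Delta^a)$ edges per node. So Steps 1--4 of iteration $j$ add, respectively, at most
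\begin{equation}\label{eq:steps}
(\Delta+1)|\cA_j|,\qquad O\Big(\sum_{i=j-\ell}^{j}|\cA_i|\Big),\qquad O\big(|\cU_j|^{1+1/k}\big),\qquad|Y_j|
\end{equation}
edges, all of them from $E_j$.

\begin{lemma}\label{lm:size}
The algorithm adds $O(N^{1+1/k})$ edges to $T$.
\end{lemma}
\begin{proof}
Edges are added only when $j\ge\ell$. By (\ref{eq:count}), each term of (\ref{eq:steps}) is $O(\Delta N/32^{j-\ell})$. Sum over $j$.
\end{proof}

\head{3.2.4~ Weight.}
The distinction between old and new edges is made for the sake of the next lemma. In it we identify $\cU_j$ with its set of cells.

\begin{lemma}\label{lm:charge}
If $k\ge k_0$, then $\sum_{j=\ell}^J\mu_{j-\ell}(\cU_j)=O(L)$.
\end{lemma}
\begin{proof}
Suppose that a cell $x$ lies in both $\cU_i$ and $\cU_j$, where $5\le j-i\le\ell$. Since $x$ lies in $\cU_i$, its cluster in $\cP_i$ holds an anchor of an unsettled remote edge of $E_i$. So this cluster belongs to an $i$-level hub. As $j-\ell\le i$, the cluster of $x$ in $\cP_{j-\ell}$ is contained in the same hub. But it holds an anchor of a new edge of $E_j$, and this edge would then be old, a contradiction.

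Hence, among any $\ell$ consecutive values of $j$, a given cell lies in $\cU_j$ for at most five. Each difference $\mu_i-\mu_{i+1}$ is nonnegative on every cell, and these differences total at most $L$. Therefore
\[
\sum_j\mu_{j-\ell}(\cU_j)=\sum_j\mu_j(\cU_j)+\sum_i\;\sum_{j:\;i<j\le i+\ell}(\mu_i-\mu_{i+1})(\cU_j)\le\sum_j96w_j|\cA_j|+5L .
\]
Here we used that the cells of $\cU_j$ lie in clusters of $\cA_j$. Lemma \ref{lm:clusters}(iii) finishes the proof.
\end{proof}

\begin{lemma}\label{lm:weight}
$\omega(H)=O(N^{1/k}L/\eps)$.
\end{lemma}
\begin{proof}
Multiply (\ref{eq:steps}) by $w_j$ and sum over $j$. By Lemma \ref{lm:clusters}(iii), Steps 1 and 4 contribute $O(\Delta L)$, and Step 2 contributes
\[
O\Big(\sum_i|\cA_i|\sum_{j\le i+\ell}w_j\Big)=O\Big(32^\ell\sum_iw_i|\cA_i|\Big)=O(L/\eps).
\]

For Step 3, first let $k\ge k_0$. If $\cU_j\ne\emptyset$, then there is a remote edge, so $|\cP_{j-\ell}|>1$. By Lemma \ref{lm:clusters}(i), $w_j|\cU_j|\le32^\ell\mu_{j-\ell}(\cU_j)$. Since $|\cU_j|^{1/k}\le\Delta$, Lemma \ref{lm:charge} bounds the contribution by $O(\Delta L/\eps)$.

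For $k<k_0$ we use the geometric sum of \cite{CDNS92,ES}. By (\ref{eq:count}), the contribution is of order at most
\[
\sum_{i\ge0}w_{i+\ell}\,(N/32^i)^{1+1/k}=32^\ell LN^{1/k}\sum_{i\ge0}32^{-i/k}=O(k_0N^{1/k}L/\eps).\qedhere
\]
\end{proof}

\head{3.2.5~ Running Time.}
Thanks to the anchors, no Union-Find structure is needed.

\begin{lemma}\label{lm:time}
Algorithm $HeavySp$ runs in expected time $O(m)$. Apart from the calls to Theorem \ref{th:sparse}, it is deterministic.
\end{lemma}
\begin{proof}
The tree, the tour, the sets $E_j$ and the anchors take $O(m)$ time. Masses of clusters are integer multiples of $w_0$. Each cluster keeps a pointer to the cluster of the next level that contains it.

Number the cells from $0$. For each level $i$, keep a table that gives the $\cP_i$-cluster of every cell whose number is divisible by $32^i$. It is obtained from the table of level $i-1$ in $O(N/32^i)$ time. The table of level $j-\ell$ locates any anchor of an edge of $E_j$ in constant time.

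In iteration $j\ge\ell$, sweep the hierarchy downward from level $j$ to level $j-\ell$. This finds, for every cluster of $\cP_{j-\ell}$, its ancestor in $\cP_j$ and a hub of level in $[j-\ell,j-5]$ that contains it, if one exists. By (\ref{eq:count}) the sweep takes $O(N/32^{j-\ell})$ time.

The ball growing of Step 1 scans only nodes that it deletes. The other steps are linear in the sizes of their graphs. So iteration $j$ takes $O(|E_j|+N/32^{j-\ell})$ time for $j\ge\ell$, and $O(N/32^j)$ time for $j<\ell$. The sum is $O(m)$.
\end{proof}

\head{3.2.6~ Summary.}
Every edge heavier than $w_\ell/64=O(L/(\eps N))$ belongs to some $E_j$ or is $1$-spanned by $T$. Lemmas \ref{lm:stretch}--\ref{lm:time} thus give the following.

\begin{corollary}\label{cor:heavy}
There is an absolute constant $C$ with this property. For any $k\ge1$, $0<\eps\le1$ and $1\le N\le n$, one can find in expected time $O(m)$ a subgraph with $O(n+N^{1+1/k})$ edges and lightness $O(N^{1/k}/\eps)$ that $((2k-1)(1+\eps))$-spans every edge heavier than $CL/(\eps N)$.
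\end{corollary}

Take $N=n$, and apply Theorem \ref{th:sparse} to the edges of weight at most $CL/(\eps n)$. This adds $O(n^{1+1/k})$ edges, of total weight $O(n^{1/k}L/\eps)$. We have proved our main result.

\begin{theorem}\label{th:main}
Given a connected weighted graph with $n$ vertices and $m$ edges, an integer $k\ge1$ and a number $0<\eps\le1$, one can build a $((2k-1)(1+\eps))$-spanner with $O(n^{1+1/k})$ edges and lightness $O(n^{1/k}/\eps)$ in expected time $O(m)$. All hidden constants are absolute.
\end{theorem}

\section{Variants of the Construction}\label{sec:var}

\subsection{First Variant (Exact Stretch)}

Let $k\ge2$. Heavy edges see fewer clusters, so for them we can afford the parameter $k-1$. Apply Corollary \ref{cor:heavy} with $k-1$ in place of $k$, with $\eps=1/k$, and with $N=\lceil n^{1-1/k^2}\rceil$. The stretch is $(2k-3)(1+1/k)<2k-1$. Since $(1-1/k^2)/(k-1)=1/k+1/k^2$, the size is $O(n^{1+1/k})$ and the lightness is $O(kn^{1/k+1/k^2})$.

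Apply Theorem \ref{th:sparse}, with parameter $k$, to the edges of weight at most $CkL/N$. This adds $O(n^{1+1/k})$ edges, of total weight $O(n^{1+1/k}\cdot kL/N)=O(kn^{1/k+1/k^2}L)$.

If $k>\lambda=\lceil(\log n)/k\rceil$, we instead use Theorem \ref{th:main} with parameters $k^-$ and $\eps=1/\lambda$. By (\ref{eq:kminus}), the stretch is at most $2k-1$, the size is $O(n^{1+1/k})$, and the lightness is $O(\lambda n^{1/k})$. The two cases combine as follows.

\begin{theorem}\label{th:exact}
Let $k\ge2$ and $K=\min\{k,\lceil(\log n)/k\rceil\}$. For any connected weighted graph, a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges and lightness $O(Kn^{1/k+1/k^2})$ can be built in expected time $O(m)$.
\end{theorem}

\subsection{Second Variant (Removing the Randomness)}

The proof of Theorem \ref{th:main} uses randomness only through Theorem \ref{th:sparse}, in Step 3 and for the light edges. For constant $\eps$, use Theorem \ref{th:LS} in both places. The size, weight and time estimates are unchanged, and the stretch becomes $(2k-1)(1+\eps)^2$. Running this version with $\eps/3$ gives the next statement.

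\begin{theorem}\label{th:det}
For any constant $0<\eps\le1$, any $k\ge1$ and any connected weighted graph, a $((2k-1)(1+\eps))$-spanner with $O(n^{1+1/k})$ edges and lightness $O(n^{1/k})$ can be built deterministically in time $O(m)$.
\end{theorem}

\section{A Matching Lower Bound for Stretch 3}\label{sec:lower}

For $k=2$, Theorems \ref{th:main} and \ref{th:exact} give lightness $O(\min\{\sqrt n/\eps,n^{3/4}\})$, where $1/0=\infty$. No construction does better, whatever its running time.

\begin{theorem}\label{th:lower}
For every sufficiently large $n$ and every $0\le\eps\le1/2$, there is an $n$-vertex weighted graph all of whose $(3(1+\eps))$-spanners have lightness $\Omega(\min\{\sqrt n/\eps,\;n^{3/4}\})$.
\end{theorem}
\begin{proof}
Let $q$ be the largest power of two with $4q^2+1\le n$. Let $W\ge1$ be the largest power of two with $W\le\min\{\sqrt q,1/(2\eps)\}$. Take $q^2$ \emph{points} $(x,y)\in\mathbb F_q^2$ and $q^2$ \emph{lines} $(s,b)\in\mathbb F_q^2$. Join a point and a line by an \emph{incidence edge} of weight $W$ if $y=sx+b$. There are $q^3$ incidence edges. They contain no $4$-cycle, since two points lie on at most one line.

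As $W^2\le q$, there are $\mathbb F_2$-subspaces $U,U'\subseteq\mathbb F_q$ of size $W$ with $U\cap U'=\{0\}$. In the manner of \cite{AM20}, split the points into classes $\{x\}\times(y+U)$ and the lines into classes $\{s\}\times(b+U')$. At most one incidence edge joins two given classes. Indeed, $y=sx+b$ and $y'=sx+b'$ imply $y-y'=b-b'\in U\cap U'$.

Give each of the $2q^2/W$ classes a new center, joined to its members by edges of weight $1$. Join all centers to a new root by edges of weight $3W$. Attach leaves to the root by edges of weight $1$ until there are $n$ vertices. These edges form a spanning tree of weight at most $8q^2+n=O(q^2)$.

Let $e$ be an incidence edge, and let $P$ be a simple path between its endpoints that avoids $e$. We claim that $\omega(P)\ge3W+2$. If $P$ visits the root, then $\omega(P)\ge6W$. Otherwise $P$ changes class only along incidence edges, and it uses an odd number of them. This number is not one, since $e$ is the only edge between its two classes. If it is five or more, then $\omega(P)\ge5W$. If it is three, then $P$ must also pass through a center, because there is no $4$-cycle of incidence edges. This costs two edges of weight $1$, and the claim follows.

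Since $3(1+\eps)W\le3W+3/2$, every $(3(1+\eps))$-spanner contains all incidence edges. Its lightness is $\Omega(q^3W/q^2)=\Omega(qW)$, as required.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADFSW19} S.~Alstrup, S.~Dahlgaard, A.~Filtser, M.~St\"ockel and C.~Wulff-Nilsen. Constructing light spanners deterministically in near-linear time. ESA 2019; arXiv:1709.01960.
\bibitem{ADDJS93} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 1993.
\bibitem{Awe85} B.~Awerbuch. Complexity of network synchronization. \emph{J. ACM}, 1985.
\bibitem{AM20} M.~Axenovich and R.~R.~Martin. Splits with forbidden subgraphs. arXiv:2006.14466.
\bibitem{Bar96} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
\bibitem{BS07} S.~Baswana and S.~Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. \emph{Random Struct. Algorithms}, 2007.
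\bibitem{Bod23} G.~Bodwin. An alternate proof of near-optimal light spanners. arXiv:2305.18647.
\bibitem{BF24} G.~Bodwin and J.~Flics. A lower bound for light spanners in general graphs. arXiv:2406.04459.
\bibitem{BLW17} G.~Borradaile, H.~Le and C.~Wulff-Nilsen. Minor-free graphs have light spanners. FOCS 2017.
\bibitem{CDNS92} B.~Chandra, G.~Das, G.~Narasimhan and J.~Soares. New sparseness results on graph spanners. SoCG 1992.
\bibitem{CW18} S.~Chechik and C.~Wulff-Nilsen. Near-optimal light spanners. \emph{ACM Trans. Algorithms}, 2018.
\bibitem{EN19} M.~Elkin and O.~Neiman. Efficient algorithms for constructing very sparse spanners and emulators. SODA 2017.
\bibitem{ENS15} M.~Elkin, O.~Neiman and S.~Solomon. Light spanners. \emph{SIAM J. Discrete Math.}, 2015.
\bibitem{ES} M.~Elkin and S.~Solomon. Fast constructions of light-weight spanners for general graphs. SODA 2013; arXiv:1207.1668.
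\bibitem{FS20} A.~Filtser and S.~Solomon. The greedy spanner is existentially optimal. \emph{SIAM J. Comput.}, 2020.
\bibitem{FW94} M.~Fredman and D.~Willard. Trans-dichotomous algorithms for minimum spanning trees and shortest paths. \emph{J. Comput. Syst. Sci.}, 1994.
\bibitem{HZ96} S.~Halperin and U.~Zwick. Linear time deterministic algorithm for computing spanners for unweighted graphs. Manuscript, 1996; stated in \cite[Section 2]{LS22}.
\bibitem{LS22} H.~Le and S.~Solomon. Near-optimal spanners for general graphs in (nearly) linear time. SODA 2022; arXiv:2108.00102.
\bibitem{LS23} H.~Le and S.~Solomon. A unified framework for light spanners. STOC 2023; full versions arXiv:2106.15596 and arXiv:2111.13748.
\bibitem{LinS93} N.~Linial and M.~Saks. Low diameter graph decompositions. \emph{Combinatorica}, 1993.
\bibitem{MPVX15} G.~Miller, R.~Peng, A.~Vladu and S.~C.~Xu. Improved parallel algorithms for spanners and hopsets. SPAA 2015.
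\bibitem{PS89} D.~Peleg and A.~Sch\"affer. Graph spanners. \emph{J. Graph Theory}, 1989.
\bibitem{RTZ05} L.~Roditty, M.~Thorup and U.~Zwick. Deterministic constructions of approximate distance oracles and spanners. ICALP 2005.
\bibitem{RZ04} L.~Roditty and U.~Zwick. On dynamic shortest paths problems. ESA 2004.
\bibitem{Tho99} M.~Thorup. Undirected single-source shortest paths with positive integer weights in linear time. \emph{J. ACM}, 1999.
\bibitem{TZ05} M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J. ACM}, 2005.
\end{thebibliography}

\end{document}
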